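\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\B{\mathbf B}
\newcommand\Hig{\mathbf H}
\newcommand\cat{\mathbf C}
\newcommand\Bun{\operatorname{Bun}}
\newcommand\ms{\operatorname{SS}}
\newcommand\pr{\operatorname{pr}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\At{At}

\title{Topological invariance of twisted automorphic sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

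\begin{abstract}
We study sheaves with nilpotent microsupport on the stack of $G$-bundles on a curve, twisted by an arbitrary gerbe.
We show that their categories form a local system over the moduli of curves.
In particular, the automorphic side of the quantum Betti geometric Langlands conjecture depends only on the underlying surface, for every reductive group and every value of the quantum parameter.
The proof uses no Hecke operators.
It builds generators by following the Hitchin flow, and controls them by an estimate for the microsupport of the diagonal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A conic Lagrangian in a cotangent bundle determines a category, namely that of the sheaves whose microsupport it contains.
When the Lagrangian moves in a family, one can ask whether the category stays the same.
This is so if the motion comes from a homogeneous Hamiltonian isotopy \cite{GKS}, but it can fail when the singularities of the Lagrangian change.

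An important instance is the global nilpotent cone in $T^*\Bun_G(C)$, where $C$ is a smooth projective complex curve and $G$ is a connected reductive group.
Both the stack and the cone depend on the complex structure of $C$.
Ben-Zvi and Nadler conjectured that the category does not \cite[Conjecture~4.14]{BN}, and Nadler and Yun that it forms a local system over the moduli of curves \cite[Conjecture~4.4.3]{NY}.
Nadler and Shende proved an analogue for microsheaves on smooth moduli spaces of stable Higgs bundles \cite{NS}.
The conjecture of Nadler and Yun was recently proved by F{\ae}rgeman and Kj{\ae}rsgaard \cite{FK}, for complex coefficients and simply connected derived group.
They use Eisenstein series, Whittaker coefficients and Beilinson's spectral projector, which is a colimit of Hecke operators.

The same question arises in the \emph{quantum} Betti Langlands conjecture \cite[Section~4]{BN}.
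There one takes sheaves with monodromy $q$ around the determinant line bundle.
Their category is expected to match one obtained by integrating a quantum group over the surface \cite{BBJ}, and so should be a topological invariant.
However, if $G$ is semisimple and $q$ is not a root of unity, there are no nontrivial Hecke operators from which to build a projector.
To our knowledge the invariance has remained open for such twistings.
In this paper we prove it for all twistings at once.

Let $S$ be a smooth complex Deligne--Mumford stack of finite type, let $X\to S$ be a family of smooth connected projective curves of genus $g\ge1$, and set $\B=\Bun_G(X/S)$.
Let $k$ be a commutative noetherian ring of finite global dimension.
Let $\mathcal G$ be a gerbe on the analytic stack $\B$ for the discrete group $k^\times$.
For a $C^\infty$ manifold $M$ mapping to $S$, we write $\cat(M)$ for the category of $\mathcal G$-twisted sheaves on $\B\times_SM$ with microsupport in the universal nilpotent cone (Definition~\ref{def:cat}).
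If $M$ is a point $s$, this is the category of twisted sheaves on $\Bun_G(X_s)$ with nilpotent microsupport.

\begin{theorem}\label{thm:main}
Let $M$ be a contractible manifold mapping to $S$.
For every point of $M$, with image $s\in S$, the restriction functor $\cat(M)\to\cat(s)$ is an equivalence.
\end{theorem}

The determinant twisting with parameter $q\in k^\times$ is the image of the $\mathbb Z$-gerbe of logarithms of $\det R\Gamma(X_s,\ad E)$ under $1\mapsto q$.
It is defined over $\mathcal M_g$, so we may take $M$ to be Teichm\"uller space.

\begin{corollary}
Let $g\ge2$ and $q\in k^\times$.
Up to equivalence, the category of $q$-twisted sheaves on $\Bun_G(C)$ with nilpotent microsupport is the same for all curves $C$ of genus $g$.
It carries an action of the mapping class group.
\end{corollary}

To prove the theorem we have to deform the compact generators of $\cat(s)$.
These corepresent sections over balls in a chart $u\colon U\to\B$.
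On a manifold such objects are obtained by \emph{wrapping} a ball with positive Hamiltonian flows \cite{Kuo}; see also \cite{Tam,Chiu}.
We wrap with a norm $H$ of the Hitchin map, apply $u_!$, and let the time $w$ tend to infinity.

Both of the last two steps could create covectors in the direction of $S$.
The first is governed by the sheaf $\Delta_!k$, where $\Delta$ is the diagonal of $\B$, which is not proper.
We show that this sheaf is nevertheless non-characteristic over $S$.
For the second, properness of the Hitchin map shows that the $S$-component of a covector grows at most like $(1+w)H$, while only covectors with $(1+w)H\to0$ survive in the limit.
A similar balance underlies the deformation invariance of symplectic cohomology.

\subsection*{Contents}

Section~\ref{sec:sheaves} collects the microlocal tools and Section~\ref{sec:higgs} the required facts on Higgs bundles.
In Section~\ref{sec:diagonal} we estimate the microsupport of the diagonal.
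The wrapping is carried out in Section~\ref{sec:wrapping}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:constancy}.

\subsection*{Future directions}

We do not treat marked points or nodal curves.
It would be interesting to compare the mapping class group action obtained here with the one on the quantum character stacks of \cite{BBJ}.

\section{Twisted sheaves on stacks}\label{sec:sheaves}

All categories are stable $\infty$-categories and all functors are derived.
Sheaves are unbounded complexes of sheaves of $k$-modules in the classical topology.
The microlocal theory of \cite{KS} is available in this generality by \cite{RS}.
A twisted sheaf is locally an ordinary sheaf, up to a local system of rank one, so it has a microsupport $\ms$.
On a smooth stack, sheaves and microsupports are defined on smooth charts.

We freely use the estimates for proper direct images and non-characteristic inverse images \cite[Propositions~5.4.4 and~5.4.13]{KS}, and for tensor products and internal Homs \cite[Proposition~5.4.14]{KS}.
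We also use that a sheaf whose microsupport lies in a closed $\CC^\times$-conic isotropic complex analytic set is weakly $\CC$-constructible, and that its microsupport is then a complex Lagrangian \cite[Theorem~8.5.5]{KS}.
These statements are local on the target, so they hold for twisted sheaves.
The same is true of Tamarkin's estimate for non-proper direct images.

\begin{proposition}[{\cite[Theorem~1.16]{GS}}]\label{prop:nonproper}
Let $F$ be a sheaf on $Y\times\RR^n$ and let $\pr$ be the projection to the manifold $Y$.
For every $\eta\in\ms(\pr_!F)$ there are $(\eta_i;t_i,\theta_i)\in\ms(F)$ with $\eta_i\to\eta$ and $\theta_i\to0$.
Here $t_i\in\RR^n$ and $\theta_i\in T^*_{t_i}\RR^n$.
\end{proposition}

We choose the sign of Hamiltonian flows so that the next statement holds.

\begin{proposition}[\cite{GKS}]\label{prop:gks}
Let $f$ be a smooth function on $T^*Y\setminus0$, positively homogeneous of degree one, with support compact modulo dilations.
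Let $\psi^w$ be its flow.
There are $\delta>0$ and a compact set $Y_0\subset Y$ such that every twisted sheaf $T$ on $Y$ extends to a twisted sheaf on $Y\times(-\delta,\delta)$ with the following properties.
It is constant in $w$ outside $Y_0$, and the nonzero covectors in its microsupport have the form
\[
(\psi^w(\eta);\,w,\,-f(\eta)),\qquad \eta\in\ms(T)\setminus0.
\]
\end{proposition}

\begin{proof}
Without a twist, one composes $T$ with the kernel of \cite[Theorem~3.7]{GKS}.
At $w=0$ this kernel is the constant sheaf on the diagonal, and it is locally constant away from the projection of the graph of the flow.
For small $w$ it is therefore supported in a tubular neighborhood of the diagonal.
There the two pullbacks of the gerbe are canonically identified, so the kernel also acts on twisted sheaves.
\end{proof}

Until the final proof we work \'etale locally on $S$.
So we assume that $S$ is a variety and that $X\to S$ has a section $x_0$ with a local coordinate.
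For a covector $\eta$ on a space smooth over $S$ we write $\bar\eta$ for its image in the relative cotangent bundle.
A conic set is \emph{non-characteristic} over $S$ if it contains no $\eta\ne0$ with $\bar\eta=0$.

Fix a nondegenerate invariant form on $\mathfrak g$.
The points of $T^*(\B/S)$ are then Higgs bundles $(E,\xi)$, where $\xi\in H^0(X_s,\ad E\otimes K)$ and $K$ is the canonical bundle.
The nilpotent ones form a Lagrangian $\Lambda_s$ in each fiber \cite{Lau,Fal,Gin}.

\begin{theorem}[{\cite{NY}; see \cite[Section~3.1]{FK}}]
There is a closed conic Lagrangian $\Lambda\subset T^*\B$, non-characteristic over $S$, which $\eta\mapsto\bar\eta$ maps bijectively onto $\bigcup_s\Lambda_s$.
\end{theorem}

\begin{definition}\label{def:cat}
For a manifold $M$ over $S$, let $\Lambda_M$ be the image of $\Lambda$ under pullback of covectors to $\B_M=\B\times_SM$.
Let $\cat(M)$ be the category of $\mathcal G$-twisted sheaves on $\B_M$ with microsupport in $\Lambda_M$.
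\end{definition}

The set $\Lambda_M$ is closed and non-characteristic over $M$.
The categories $\cat(M)$ are closed under colimits and are preserved by pullback in $M$.
The argument for the following criterion is taken from \cite[Section~3.1]{FK}.

\begin{lemma}\label{lem:criterion}
Let $V\subset S$ be open and let $F$ be a twisted sheaf on $\B_V$.
Suppose that $\ms(F)$ is a non-characteristic complex Lagrangian and that $\bar\eta$ is nilpotent for all $\eta\in\ms(F)$.
Then $F\in\cat(V)$.
\end{lemma}

\begin{proof}
Work on a chart and let $L$ be an irreducible component of $\ms(F)$.
The map $\eta\mapsto\bar\eta$ is finite on $L$ and on $\Lambda$, since both are conic and non-characteristic.
By dimension, the image of $L$ equals the image of a component $L'$ of $\Lambda_V$.
Thus $L$ and $L'$ are conormal varieties of the same subvariety, and $L=L'$.
\end{proof}

\section{Higgs bundles}\label{sec:higgs}

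Let $p_i$ be homogeneous generators of $\CC[\mathfrak g]^G$, of degrees $d_i$, and let $d$ be a common multiple of the $d_i$.
Choose Hermitian metrics on the bundles $H^0(X_s,K^{d_i})$ over $S$ and set
\begin{equation}\label{eq:H}
H(E,\xi)=\Bigl(\sum_i\|p_i(\xi)\|^{2d/d_i}\Bigr)^{1/2d}.
\end{equation}
This function is even, positively homogeneous of degree one, and vanishes exactly on the nilpotent Higgs bundles.
We write $H(\eta)=H(\bar\eta)$.

\subsection{Bounded families}

A reduction $E_P$ of $E$ to a parabolic subgroup $P$ is \emph{invariant} if $\xi$ takes values in $\ad E_P$.
Let $\iota(E,\xi)$ be the maximum of $\deg\ad E_P$ over all invariant reductions.
Exhaust $\pi_1(G)$ by an increasing sequence of finite sets $\Pi_m$.
Let $\Hig_m$ be the set of Higgs bundles with $\iota(E,\xi)\le m$ and degree in $\Pi_m$, and let
\[
\B_m=\{E:(E,0)\in\Hig_m\}.
\]
The $\B_m$ are open substacks of finite type that exhaust $\B$, and $\iota(E,0)$ is attained at the canonical reduction \cite{Beh}.
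Every Higgs bundle with $E\in\B_m$ lies in $\Hig_m$.

We need the properness of the Hitchin map in the following form.

\begin{theorem}[{\cite{Fal,Sim}; for families see \cite{dC,HH}}]\label{thm:proper}
Let $L$ be a connected reductive group.
The stack of semistable $L$-Higgs bundles of a fixed degree on the fibers of $X\to S$ is of finite type.
It has a good moduli space, which is proper over the relative Hitchin base.
\end{theorem}

Call a set of points of a stack \emph{bounded} if it lies in the image of a compact subset of a smooth chart.
Any surjective chart can be used to test this, because smooth maps have local analytic sections.
From now on we fix a compact set $S_0\subset S$.

\begin{lemma}\label{lem:bounded}
\leavevmode
\begin{enumerate}
\item The points of $\B_m$ over $S_0$ form a bounded subset of $\B_m$.
\item The points of $\Hig_m$ over $S_0$ with $H\le1$ form a bounded subset of $T^*(\B/S)$.
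\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (ii).
By \cite{DP}, $(E,\xi)$ has an invariant reduction to a parabolic $P$, with Levi quotient $L$, such that the induced $L$-Higgs bundle is semistable and its slope is positive on the roots of the unipotent radical.
The sum of these positive numbers is $\deg\ad E_P\le m$.
So only finitely many standard parabolics and degrees in $\pi_1(L)$ occur.

Conjugation by a cocharacter specializes $(E,\xi)$ to the $G$-Higgs bundle induced from $L$.
We specialize further to a closed point of the stack of semistable $L$-Higgs bundles.
Neither step changes the $p_i(\xi)$.
Since $\mathfrak l/\!\!/L\to\mathfrak g/\!\!/G$ is finite, Theorem~\ref{thm:proper} shows that these closed points lie over a compact subset of the moduli space.

\'Etale locally on its moduli space, the stack is a quotient of an affine scheme by a reductive group \cite{AHR}.
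The Kempf--Ness set of such a scheme meets every closed orbit and is proper over the quotient \cite{Schw}.
Hence the specializations lie in the image of a compact subset of a chart of $T^*(\B/S)$.
The image of a compact neighborhood of this subset contains every point that specializes to one of them.
This proves (ii).

For (i) we apply the same argument with $\xi=0$.
The bundles induced from semistable $L$-bundles of the degrees in question have $P$ as their canonical reduction, so they lie in $\B_m$.
The compact set and its neighborhood can therefore be chosen over $\B_m$.
\end{proof}

\subsection{Level charts and the Hitchin flow}

Given $n$, let $D=\ell x_0$ with $\ell$ large.
Let $U$ be the space of bundles in $\B_n$ with a trivialization along $D$.
It is a separated scheme, smooth over $S$, and $u\colon U\to\B_n$ is a torsor under $G_D=G(\CC[z]/z^\ell)$.
We take $\ell$ so large that $H^0(X_s,\At(E)(-D))=0$ for all $E\in\B_n$, where $\At(E)$ is the Atiyah bundle.
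We call $U$ a \emph{level chart}.

The fibers of $T^*(U/S)$ are the spaces $H^0(X_s,\ad E\otimes K(D))$.
The moment map $\mu$ of $G_D$ takes the polar part, and a covector on $U$ comes from $\B$ if and only if $\mu$ vanishes on it.
Extend the chosen metrics to $H^0(X_s,K^{d_i}(d_iD))$.
Then \eqref{eq:H} defines a continuous $G_D$-invariant function $H$ on all of $T^*U$, smooth where it is positive.
Let $\phi^w$ be its Hamiltonian flow.
As $H$ depends only on $\bar\eta$, the flow preserves the fibers over $S$, commutes with adding covectors from $S$, and covers the fiberwise flow on $T^*(U/S)$.

By Lemma~\ref{lem:bounded}(ii) and rescaling of $\xi$, for each $m$ we can choose $n\ge m$ and a level chart $U$ of $\B_n$ such that all bundles underlying $\Hig_m|_{S_0}$ lie in $\B_n$.
We can also arrange that there is a compact set
\[
Z\subset\{\mu=0,\ H=1\}\subset T^*(U/S)
\]
whose image contains all points of $\Hig_m|_{S_0}$ with $H=1$.
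We say that such a $U$ is \emph{adapted} to $m$.

\begin{lemma}\label{lem:flow}
Let $U$ be adapted to $m$.
Let $\eta\in T^*U$ lie over $S_0$, with $\mu(\eta)=0$, $H(\eta)>0$ and $\bar\eta\in\Hig_m$.
Then $\phi^w(\eta)$ is defined for all $w\in\RR$ and has the same properties.
\end{lemma}

\begin{proof}
Every linear form on $\bigoplus_iH^0(X_s,K^{d_i}(d_iD))$ is given by integration against $(0,1)$-forms $\beta_i$, with values in $K^{1-d_i}$, supported away from $D$.
The flow of $\sum_i\int\beta_i\,p_i(\xi)$ fixes $\xi$ and changes the Dolbeault operator of $E$ to
\[
\bar\partial+w\sum_i\beta_i\,\nabla p_i(\xi),
\]
see \cite{Hit,Mar}.
These flows preserve the $p_i(\xi)$, so each trajectory of $H$ in $T^*(U/S)$ has this form.

If $\xi$ lies in a parabolic subalgebra $\mathfrak p$, then $p_i$ is constant on $\xi+\mathfrak p^\perp$, and hence $\nabla p_i(\xi)\in\mathfrak p$.
So invariant reductions remain holomorphic along the trajectory.
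As we can also reverse time, $\iota$ is constant along it.
The formula therefore defines a curve in $\Hig_m$ for all $w$, and its underlying bundles stay in $\B_n$.
The remaining component of $\phi^w(\eta)$, along $T^*S$, is found by integrating a continuous function of $w$.
\end{proof}

\section{Microsupport of the diagonal}\label{sec:diagonal}

Let $U$ be a level chart.
A $C^\infty$ splitting of its cotangent sequence lets us write $\eta=(\bar\eta,\tau(\eta))$ with $\tau(\eta)\in T^*S$.
The splitting need not be $G_D$-invariant.
We have to bound the resulting error uniformly over this non-compact group.

\subsection{Gauge transformations}

\begin{lemma}\label{lem:cartan}
There are representations $\rho_1,\dots,\rho_r$ of $G$ and a constant $c$ such that for all $h\in G$ and $\xi,A\in\mathfrak g$,
\[
|\langle\xi,A\rangle|\le c\,\bigl(|\xi|+|\Ad_h\xi|\bigr)\sum_j\frac{|\rho_j(h)\,d\rho_j(A)|}{|\rho_j(h)|}.
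\]
\end{lemma}

\begin{proof}
Take irreducible representations whose highest weights $\lambda_j$ are regular and span $\mathfrak t^*$.
Use norms invariant under a maximal compact subgroup, and operator norms on endomorphisms.
By the Cartan decomposition we may assume that $h$ is a positive real element of the maximal torus, with $\alpha(h)\ge1$ for all positive roots $\alpha$.
Then $|\rho_j(h)|=\lambda_j(h)$.

Write $A=A_0+\sum A_\alpha$.
Consider the blocks of $\rho_j(h)d\rho_j(A)$ from weight $\lambda_j$ to $\lambda_j$, from $\lambda_j-\alpha$ to $\lambda_j$, and from $\lambda_j$ to $\lambda_j-\alpha$.
They show that the sum in the statement is at least a positive constant times
\[
|A_0|+\sum_{\alpha>0}\bigl(|A_\alpha|+\alpha(h)^{-1}|A_{-\alpha}|\bigr).
\]
In $\langle\xi,A\rangle$ the components $A_0$ and $A_\alpha$ are paired with vectors of norm at most $|\xi|$.
The component $A_{-\alpha}$ is paired with $\xi_\alpha$, whose norm is at most $\alpha(h)^{-1}|\Ad_h\xi|$.
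\end{proof}

\begin{proposition}\label{prop:gauge}
For every compact subset of $U$ there is a constant $c$ such that
\[
|\tau(\gamma\eta)-\tau(\eta)|\le c\,\bigl(|\bar\eta|+|\gamma\bar\eta|\bigr)
\]
whenever $\gamma\in G_D$ and both $\eta$ and $\gamma\eta$ are based in that subset.
\end{proposition}

\begin{proof}
Adding a covector from $S$ to $\eta$ changes neither side, so we may take $\tau(\eta)=0$.
By homogeneity and compactness it suffices to prove the following.
Let $\eta_i$ be based at $y_i$, and suppose that $y_i$ and $\gamma_iy_i$ converge in $U$.
If $\eta_i\to0$ and $\gamma_i\bar\eta_i\to0$, then $\gamma_i\eta_i\to0$ along a subsequence.

By deformation theory,
\[
T^*_yU=\bigl(H^0(X_s,\At(E_y)^*\otimes K(D))\oplus T_s^*S\bigr)\big/H^0(X_s,K^2(D)),
\]
where $E_y$ denotes the universal bundle at $y$.
The first summands form a vector bundle over $U$ by our choice of $\ell$.
So we can represent $\eta_i$ by $(\theta_i,\sigma_i)\to0$.
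The element $\gamma_i$ determines an isomorphism $h_i\colon E_{y_i}\to E_{\gamma_iy_i}$.
The covector $\gamma_i\eta_i$ is represented by $(\theta_i',\sigma_i)$, where $\theta_i'$ is the transport of $\theta_i$ by $h_i$.
In a coordinate $z$ and local trivializations, write $\theta_i=(a_i,\xi_i)$, dually to the splitting of $\At$ into $\partial_z$ and $\mathfrak g$.
Then
\begin{equation}\label{eq:transform}
\xi_i'=\Ad_{h_i}\xi_i,\qquad a_i'=a_i+\langle\xi_i,\,h_i^{-1}\partial_zh_i\rangle .
\end{equation}

Each $\rho_j(h_i)$ is a holomorphic map between associated vector bundles.
Divide it by its supremum norm on the curve.
By Montel's theorem, after passing to a subsequence, the resulting maps converge to a nonzero holomorphic map on the limit curve.
(This amounts to taking a limit in the Drinfeld--Lafforgue--Vinberg compactification of the diagonal, cf.~\cite{Schi}.)

Choose a closed disc away from $D$ on which none of these finitely many limits vanishes.
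Extend the coordinate and trivializations on this disc to nearby parameters.
The ratios $|\partial_z\rho_j(h_i)|/|\rho_j(h_i)|$ are unchanged by our rescaling, so they are bounded on the disc for large $i$.
Since $\xi_i$ and $\xi_i'$ tend to zero, Lemma~\ref{lem:cartan} and \eqref{eq:transform} show that $\theta_i'\to0$ on the disc.

It follows that $\theta_i'\to0$.
Otherwise a subsequence of $\theta_i'/|\theta_i'|$ would converge to a nonzero holomorphic section that vanishes on a disc.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $U$ be adapted to $m$.
Let $\Sigma$ be a conic set of covectors as in Lemma~\ref{lem:flow}, compact modulo dilations.
There are a compact set $U_0\subset U$ and a constant $c$ with the following property.
For all $\eta\in\Sigma$ and $w\ge0$ there is $\gamma\in G_D$ such that $\gamma\phi^w(\eta)$ is based in $U_0$ and
\[
|\gamma\phi^w(\eta)|\le c\,(1+w)\,H(\eta).
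\]
\end{corollary}

\begin{proof}
We may assume $H(\eta)=1$, so that $\eta$ lies in a compact set.
Choose $\delta>0$ such that the flow is defined on the compact set $Z$ up to time $\delta$.
First move $\bar\eta$ into $Z$ by an element of $G_D$.
Then alternately flow for time at most $\delta$ and move back into $Z$, which is possible by Lemma~\ref{lem:flow}.
Each flow changes $\tau$ by a bounded amount by compactness.
Each move does so by Proposition~\ref{prop:gauge}.
Since the flow commutes with $G_D$, we reach a translate of $\phi^w(\eta)$ after at most $1+w/\delta$ rounds.
\end{proof}

\subsection{The kernel}

Let $\Delta\colon\B\to\B\times_S\B$ be the diagonal.
We regard $\Delta_!k$ as a sheaf twisted by $\mathcal G\boxtimes\mathcal G^{-1}$.
It is a relative version of the pseudo-identity kernel of \cite{DG}.
Every covector on a fiber product over $S$ has the form $[\eta_1,\eta_2]=\pr_1^*\eta_1+\pr_2^*\eta_2$.

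\begin{theorem}\label{thm:diagonal}
The set $R=\ms(\Delta_!k)$ has the following properties.
\begin{enumerate}
\item It is non-characteristic over $S$.
\item If $[\eta_1,\eta_2]\in R$, then $H(\eta_1)=H(\eta_2)$.
\item On each algebraic chart it lies in a closed conic isotropic subvariety.
\end{enumerate}
\end{theorem}

\begin{proof}
We may check (i) and (ii) on $U\times_SU$ for level charts $U$.
There the kernel is the direct image with proper supports of a twisted local system on the closed submanifold
\[
\{(\gamma,\gamma y,y)\}\subset G_D\times(U\times_SU).
\]
Embed $G_D$ as a closed submanifold of a vector space and apply Proposition~\ref{prop:nonproper}.
It shows that every element of $R$ is a limit of covectors $[\gamma_i\eta_i,-\eta_i]$.
Now (ii) holds because $H$ is continuous, even and $G_D$-invariant.
If the limit comes from $S$, then $\bar\eta_i$ and $\gamma_i\bar\eta_i$ tend to zero, and the limit is that of $\tau(\gamma_i\eta_i)-\tau(\eta_i)$.
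It vanishes by Proposition~\ref{prop:gauge}, which gives (i).

For (iii), factor the base change of $\Delta$ to the chart as an open immersion followed by a proper map, and stratify these maps.
This gives an algebraic Whitney stratification of the chart along which the kernel is locally constant.
\end{proof}

\section{Wrapping}\label{sec:wrapping}

Fix $m$, a chart $U$ adapted to $m$, and a point $e$ in the interior of $S_0$.
Consider a product chart $W\times V_1\subset U$ lying over $\B_m$, with $e\in V_1\subset S_0$, together with a trivialization of $\mathcal G$ on it.

\begin{definition}
A \emph{test set} at $e$ is a closed ball $Q\subset W$ in a complex affine subspace, possibly a point, such that $\ms(k_Q)$ meets $\Lambda_e$ only in the zero section.
\end{definition}

After shrinking $V_1$, the same condition holds at every $s\in V_1$.
We set
\[
T=\mathcal Hom(k_{Q\times V_1},k_{W\times V_1})[2\dim G_D],
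\]
regarded as a twisted sheaf on $U_{V_1}$.
Every nonzero $\eta\in\ms(T)$ with $\mu(\eta)=0$ satisfies the hypotheses of Lemma~\ref{lem:flow}.

We cannot apply Proposition~\ref{prop:gks} to $H$ itself, which is neither smooth nor compactly supported.
But it will be enough to follow its flow on $\mu^{-1}(0)$.

\begin{lemma}\label{lem:movie}
There are a neighborhood $V\Subset V_1$ of $e$, an open interval $J\supset[0,\infty)$, and a twisted sheaf $\mathcal T$ on $U_V\times J$ with the following properties.
Its support is proper over $V\times J$, it restricts to $T$ at $w=0$, and
\begin{itemize}
\item[$(*)$] if $(\eta;w,\omega)\in\ms(\mathcal T)$ is nonzero and $\mu(\eta)=0$, then $\omega=-H(\eta)<0$, and $\eta=\phi^w(\eta_0)$ for some nonzero $\eta_0\in\ms(T)$ with $\mu(\eta_0)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth function $b\colon V_1\to[0,1]$ with compact support, equal to $1$ on a neighborhood $V$ of $e$.
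We construct $\mathcal T$ over $V_1$, with $(*)$ modified by using the flow of $bH$ and the formula $\omega=-bH(\eta)$.
Restriction to $V$ then gives the lemma.

Suppose that $\mathcal T$ has been constructed up to an integer time $j\ge0$.
Let $L$ be the set of nonzero covectors in $\ms(\mathcal T|_{w=j})$ over $\supp b$.
It is compact modulo dilations, and on $L\cap\mu^{-1}(0)$ the function $H$ is positive and its flow is complete.

Choose a smooth function $\chi$ which is $1$ near $0$ and vanishes on $[\frac12,\infty)$.
For $\epsilon>0$ set
\[
f_\epsilon=bH\cdot\chi\Bigl(\frac{|\mu|^2}{\epsilon^2H^2}\Bigr).
\]
This is smooth and homogeneous of degree one on the set where $(H,\mu)\ne(0,0)$.
It agrees with $bH$ near the points of this set with $\mu=0$.

The functions $b$, $H$ and $|\mu|^2$ Poisson commute.
Hence the flow of $f_\epsilon$ preserves them, and along each trajectory it is a composition of their three flows at constant speeds.
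The speed of the flow of $H$ is at most
\[
c_0=\sup_{x\ge0}|\chi(x)-2x\chi'(x)|,
\]
which does not depend on $\epsilon$.
The flow of $b$ is a translation in the fibers, so it is complete.
The flow of $|\mu|^2$ is complete too: along it, $\mu$ solves a differential equation on a sphere, and the covector is moved by a path in $G_D$ with bounded logarithmic derivative.

The points of $L$ with $|\mu|\ge\epsilon H$ do not move.
As $\epsilon\to0$, the remaining points approach $L\cap\mu^{-1}(0)$ modulo dilations.
So for small $\epsilon$ the flow of $H$ is defined on them for times in $[-c_0,c_0]$.
The flow of $f_\epsilon$ is then defined on all of $L$ for times in $[-1,1]$.

Multiply $f_\epsilon$ by a homogeneous cutoff function equal to $1$ near the set swept out by $L$.
We obtain a function to which Proposition~\ref{prop:gks} applies.
Its trajectories starting in $\ms(\mathcal T|_{w=j})$ either avoid $\mu^{-1}(0)$ or stay in it and follow $bH$.
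Applying the proposition finitely many times, and gluing along the end points of the time intervals, extends $\mathcal T$ up to time $j+1$.
The very first application also defines $\mathcal T$ for small negative times.

It remains to check $(*)$ at a time $a$ where we have glued two sheaves $F^-$ and $F^+$.
Near $w=a$ there are triangles
\[
F^-_{w<a}\to\mathcal T\to F^+_{w\ge a},\qquad F^+_{w>a}\to\mathcal T\to F^-_{w\le a}.
\]
Put $\Sigma=\ms(F^-)\cup\ms(F^+)$.
Over $w=a$, the first triangle bounds $\ms(\mathcal T)$ by $\Sigma+\RR_{\ge0}dw$ and the second by $\Sigma+\RR_{\le0}dw$.
On $\Sigma\cap\mu^{-1}(0)$ we have $\omega=-bH(\eta)$.
So on $\mu^{-1}(0)$ the intersection of the two bounds is $\Sigma$.
\end{proof}

Set $\mathcal N=(u\times\mathrm{id})_!\mathcal T$ on $\B_V\times J$, and let $\pr$ be the projection to $\B_V$.
The \emph{wrapping} of $Q$ is
\[
N_Q=\pr_!(\mathcal N_{w>0})[1].
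\]
It fits into a triangle
\begin{equation}\label{eq:triangle}
\pr_!(\mathcal N_{w\ge0})\to u_!T\to N_Q,
\end{equation}
whose formation commutes with base change in $V$.

\begin{proposition}\label{prop:nilpotent}
The wrapping $N_Q$ lies in $\cat(V)$.
\end{proposition}

\begin{proof}
Let $U_1\to\B$ be any algebraic chart.
By base change, the pullback of $\mathcal N$ to $U_1\times J$ is the direct image from $(U_1\times_SU)\times J$ of the tensor product of the pullbacks of $\Delta_!k$ and $\mathcal T$.
Everything here is restricted to $V$, and the projection is proper on the support.

If $[0,-\zeta]\in R$, then $\mu(\zeta)=0$ because $R$ comes from the stack, and $H(\zeta)=0$ by Theorem~\ref{thm:diagonal}(ii).
By $(*)$, the tensor product is therefore non-characteristic.
It follows that for each $(\eta;w,\omega)\in\ms(\mathcal N)$ there is $\zeta$ with
\begin{equation}\label{eq:composition}
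(\zeta;w,\omega)\in\ms(\mathcal T),\qquad[\eta,-\zeta]\in R .
\end{equation}
Again $\mu(\zeta)=0$, so $\omega=-H(\zeta)=-H(\eta)$.
Passing to $\mathcal N_{w>0}$ only adds nonpositive multiples of $dw$ to covectors over $w=0$.

Now use the coordinate $t=\log(1+w)$, in which $\omega\,dw=(1+w)\omega\,dt$, and apply Proposition~\ref{prop:nonproper}.
For each $\eta\in\ms(N_Q)$ we obtain $\eta_i$, $\zeta_i$ and $w_i\ge0$ as in \eqref{eq:composition} with
\[
\eta_i\to\eta,\qquad(1+w_i)\,H(\zeta_i)\to0 .
\]
We claim that there are $\gamma_i\in G_D$ such that the $\gamma_i\zeta_i$ are based in a compact subset of $U$ and their norms tend to zero.
For $\zeta_i\ne0$ this follows from $(*)$ and Corollary~\ref{cor:growth}.
For $\zeta_i=0$ it follows from Lemma~\ref{lem:bounded}(i), applied to $U/G_D$.
The set $R$ is closed and $G_D$-invariant, so a subsequence gives
\begin{equation}\label{eq:limit}
[\eta,0_y]\in R\quad\text{for some }y\in U .
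\end{equation}

By Theorem~\ref{thm:diagonal}(i) and (ii), $\ms(N_Q)$ is non-characteristic and $H$ vanishes on it.
Let $R'\supset R$ be an isotropic variety as in part (iii).
The $\eta$ satisfying \eqref{eq:limit} with $R'$ in place of $R$ form a constructible conic set.
This set is isotropic, since $(\eta,y)\mapsto[\eta,0_y]$ pulls the Liouville form back to that of $T^*U_1$.
Hence $\ms(N_Q)$ is a complex Lagrangian, and Lemma~\ref{lem:criterion} applies.
\end{proof}

\begin{proposition}\label{prop:corep}
Let $M$ be a manifold mapping to $V$ and let $F\in\cat(M)$.
Then \eqref{eq:triangle} induces an isomorphism
\[
\Hom(N_Q|_M,F)\cong\Gamma(Q\times M,u^*F),
\]
compatible with pullback in $M$.
The direct image of $u^*F|_{Q\times M}$ to $M$ is locally constant.
\end{proposition}

\begin{proof}
By $(*)$, no nonzero covector in $\ms(\mathcal T)$ has $\mu=0$ and $H=0$.
In particular $\mathcal T$ is non-characteristic for the base change to $M$, and its pullback $\mathcal T_M$ has the same property.
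Thus the microsupport of $\mathcal Hom(\mathcal T_M,\pr^!u^!F)$ consists of differences
\[
(\eta';w,0)-(\eta;w,\omega),\qquad\eta'\in\Lambda_M,\quad(\eta;w,\omega)\in\ms(\mathcal T_M).
\]
Suppose that such a difference comes from $M\times J$.
Then $\bar\eta=\bar\eta'$ is nilpotent, so $(\eta,\omega)=0$.
Hence $\bar\eta'=0$, and so $\eta'=0$.
Consequently the direct image $\mathcal H$ of this sheaf to $M\times J$ is locally constant.

It follows that
\[
\Hom\bigl(\pr_!(\mathcal N_{w\ge0})|_M,F\bigr)=\Gamma_{\{w\ge0\}}(M\times J,\mathcal H)=0 ,
\]
and therefore $\Hom(N_Q|_M,F)=\Hom(T_M,u^!F)$.
By \cite[Proposition~5.4.14]{KS}, we have $\mathcal Hom(T_M,u^!F)=k_{Q\times M}\otimes u^*F$.
The argument above, applied to $T$ in place of $\mathcal T$, shows that the direct image of this sheaf to $M$ is locally constant.
\end{proof}

\section{Local constancy}\label{sec:constancy}

Each $N_Q$ is defined near $e$, but the neighborhood depends on $Q$.
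We now show that finitely many test sets suffice for each truncation $\B_m$, which allows us to continue the generators globally.

\subsection{Generators}

By Proposition~\ref{prop:corep}, the fiber $N_{Q,s}$ corepresents $\Gamma(Q,u^*(-))$ on $\cat(s)$, so it is compact.
By Sard's theorem, every point of $U_s$ over $\B_m$ is the center of arbitrarily small full-dimensional balls that are test sets at $s$.
Hence these objects, for varying $m$, generate $\cat(s)$.

Let $\cat^m(s)$ consist of the compact objects that are left orthogonal to all objects of $\cat(s)$ vanishing on $\B_m$.
It contains $N_{Q,s}$ whenever $Q$ lies over $\B_m$.
We call $A\in\cat^m(s)$ a \emph{generator} if its thick closure is $\cat^m(s)$.
By \cite[Lemma~2.2]{Nee}, this holds as soon as $\Hom(A,F)=0$ implies $F|_{\B_m}=0$.

\begin{lemma}\label{lem:generators}
Let $S_1\subset S$ be a smooth algebraic curve through $e$.
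There are test sets $Q_1,\dots,Q_r$ at $e$ such that $\bigoplus_iN_{Q_i,s}$ is a generator of $\cat^m(s)$ for all $s\in S_1$ near $e$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bounded}(i), a compact subset of $u^{-1}(\B_m)$ surjects onto $\B_m|_{S_0}$.
So it suffices to treat a neighborhood of one point $x\in U_e$ over $\B_m$.
Work in a product chart with $W\subset\CC^n$ centered at $x$.

For each $j$ there is a closed algebraic subset $Y_j\subset U_{S_1}$ with the following two properties.
All its fibers have dimension at most $j$.
Moreover, if the projection to $U_s$ of a component of $\Lambda_s$ has dimension at most $j$, then it lies in $Y_j$.
To construct $Y_j$, spread out these projections from the geometric generic fiber, take the closure, and add those in the finitely many remaining fibers.
Taking the closure does not raise the fiber dimension, because $S_1$ is a curve.

For $F\in\cat(s)$, the support of $u^*F$ is a union of projections of components of $\Lambda_s$.
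We prove the following by descending induction on $j$.
\begin{itemize}
\item[$(\mathrm P_j)$] There are a neighborhood $W_j$ of $x$ and finitely many test sets at $e$ such that, for $s\in S_1$ near $e$, every $F\in\cat(s)$ with no cohomology on these test sets satisfies $\dim(W_j\cap\supp u^*F)<j$.
\end{itemize}
Statement $(\mathrm P_{n+1})$ is trivial, and $(\mathrm P_0)$ says that $u^*F$ vanishes on $W_0$, which is what we need.

Assume $(\mathrm P_{j+1})$.
Choose a linear splitting $\CC^n=\CC^j\times\CC^{n-j}$ such that near $x$ the set $Y_{j,e}$ meets $0\times\CC^{n-j}$ at most in $x$.
We can find a ball $W'\subset\CC^j$ around $0$ and a radius $r$ such that $\overline{W'}\times\{|z|\le2r\}$ lies in $W_{j+1}$, and such that $Y_{j,s}$ avoids $\overline{W'}\times\{r\le|z|\le2r\}$ for all $s$ near $e$.
Put $W_j=W'\times\{|z|<r\}$.
Apply Sard's theorem to a stratification whose conormal bundles contain $\Lambda_e$.
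It gives $y\in W'$ and $r'\in(r,2r)$ such that $Q_y=\{y\}\times\{|z|\le r'\}$ is a test set.
We add $Q_y$ to our list.

Suppose that $F$ has no cohomology on the enlarged list, but that $Y=W_j\cap\supp u^*F$ has dimension $j$.
By $(\mathrm P_{j+1})$, the support of $u^*F$ in $W_{j+1}$ lies in $Y_{j,s}$.
So $Y\to W'$ is proper, hence finite, and therefore surjective.
For general $y'\in W'$, the restriction of $u^*F$ to $Q_{y'}$ then has finite support and a nonzero stalk.
Thus $\Gamma(Q_{y'},u^*F)\ne0$.
On the other hand, $Q_{y'}$ is a test set at $s$ for all $y'$ near $y$, so these complexes are locally constant in $y'$ near $y$.
This contradicts $\Gamma(Q_y,u^*F)=0$.
\end{proof}

\subsection{Flat objects}

\begin{definition}
An object $A\in\cat(M)$ is \emph{flat} if the following holds for every open $M'\subset M$ and every $F\in\cat(M')$.
The sheaf $M''\mapsto\Hom(A|_{M''},F|_{M''})$ on $M'$ is locally constant, and restriction identifies its stalk at each point $t$ with $\Hom(A_t,F_t)$.
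\end{definition}

Flatness is local on $M$ and is preserved by cones and retracts.
By Proposition~\ref{prop:corep}, every pullback of a wrapping is flat.
Let $\mathbf F^m(M)$ be the category of flat objects whose fibers lie in the subcategories $\cat^m(s)$.
If $M$ is contractible, then restriction to any of its points,
\begin{equation}\label{eq:res}
\mathbf F^m(M)\to\cat^m(s),
\end{equation}
is fully faithful.
Its image is thick, because the source is stable and idempotent complete.

\begin{lemma}\label{lem:ball}
On some ball $V$ around $e$ there is a finite sum $A$ of wrappings such that $A_s$ is a generator of $\cat^m(s)$ for all $s\in V$.
\end{lemma}

\begin{proof}
We may assume $\dim S>0$, as we can replace $S$ by $S\times\mathbb A^1$.
By Lemma~\ref{lem:generators}, we can choose $A$ such that $A_e$ is a generator.
Let $V$ be a ball in \'etale coordinates on which $A$ is defined.
Every point of $V$ lies on a linear disc $\Omega\subset V$ through $e$, and $\Omega$ is open in a smooth algebraic curve.

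Let $e'\in\Omega$.
Lemma~\ref{lem:generators} gives a ball $V'\subset V$ around $e'$ and $A'\in\mathbf F^m(V')$ such that $A'_s$ is a generator for all $s\in\Omega\cap V'$.
For such $s$, the object $A_s$ is a generator if and only if its thick closure contains $A'_s$.
By \eqref{eq:res}, this holds if and only if the thick closure of $A|_{V'}$ contains $A'$.
The last condition does not involve $s$.
Hence the set of $s\in\Omega$ at which $A_s$ is a generator is open and closed, and it contains $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We return to a general $S$.
The substacks $\B_m$, and with them the categories $\mathbf F^m$, are defined without local choices.
Pulling back the objects of Lemma~\ref{lem:ball} shows that \eqref{eq:res} is an equivalence for all sufficiently small contractible open subsets of $M$ and all of their points.

Cover $M$ by such sets in such a way that all nonempty finite intersections are contractible.
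By descent, $\mathbf F^m(M)$ is the limit of a diagram of equivalences.
The indexing category of this diagram has the homotopy type of $M$, which is contractible.
So \eqref{eq:res} is an equivalence for $M$ itself, at each of its points and for every $m$.

For $A\in\mathbf F^m(M)$ and $F\in\cat(M)$ we have $\Hom(A,F)=\Hom(A_t,F_t)$ at every $t\in M$.
Restriction to a fiber preserves colimits, so $A$ is compact.
If $\Hom(A,F)=0$ for all such $A$ and all $m$, then every fiber of $F$ is right orthogonal to a set of generators, and hence $F=0$.
Thus $\bigcup_m\mathbf F^m(M)$ is a family of compact generators of $\cat(M)$.
The functor $\cat(M)\to\cat(s)$ preserves colimits and maps this family fully faithfully onto a family of compact generators of $\cat(s)$.
It is therefore an equivalence.
\end{proof}

\end{document}
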